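\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\p}{\partial}
\newcommand{\x}{\times}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\q}{\mathfrak q}

\title[Constructions of Liouville forms]{Constructions of Liouville forms on almost complex manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact connected almost complex manifold of dimension at least six with non-empty boundary is a Liouville domain. Neither the indices of handles nor the number of boundary components is restricted, and the homotopy class of the form can be prescribed. The same holds for cobordisms with any given contact structure on the concave end. As an application we determine which connected hypersurfaces are fold loci of strong symplectic folds of convex type.

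\medskip
\noindent{\bf Keywords}: Liouville domain, $h$-principle, symplectic fold, foliation

\noindent{\bf AMS classification (2020)}: 53D35, 53D05, 57R17.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the existence of exact symplectic forms with convex boundary. A compact manifold carrying such a form, a Liouville domain, is almost complex and has non-empty boundary. The basic question, present since the work of Eliashberg and Gromov on convexity \cite{EG}, is whether anything else is needed. In dimension four there are further obstructions. We show that in higher dimensions there are none.

There is one classical case. An almost complex manifold of dimension $2n\ge6$ built from handles of index at most $n$ is a Weinstein domain \cite{E}. Beyond this range the literature offers examples. Liouville forms on $M\x[0,1]$ were found for some locally homogeneous $M$ in \cite{McD,Ge,MNW}, and for many $3$-manifolds in \cite{Mit,Mas}. Further domains are derived from these, see \cite{BCS,BGMZ}. Eliashberg and Murphy \cite{EM} allow arbitrary topology, but at the price of an overtwisted concave end, which can never be filled. As far as we know, the question has been open even for $S^{2n-1}\x[0,1]$.

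Hajduk and Walczak \cite{HW} construct contact forms on $M\x X$, for $X$ contact, by cutting $M$ into Liouville domains with a common contact boundary. They call this a strong symplectic fold of convex type, and they ask which manifolds have one. The existence of contact structures has since been settled in \cite{BEM}, and folds with Weinstein pieces arise from convex hypersurface theory \cite{HH,Br}. Our result says what the pieces can be in general.

Theorem \ref{main} states that a connected almost complex cobordism of dimension $2n\ge6$ with non-empty upper end is a Liouville cobordism, for any given contact structure on the lower end. The lower end may be empty. Thus $M\x[0,1]$ is a Liouville domain for every closed almost contact $M$ of dimension at least five. Likewise every closed connected stably complex $2n$-manifold, for instance $T^{2n}$ or $\C P^n$, becomes one after a ball is removed.

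The main difficulty is the handle of index $2n-1$. All other handles are reduced to it in Section \ref{mainsec}. The proof has two ingredients. The first puts the attaching hypersurface in the position in which it would appear in a Liouville connected sum \cite{Av} (Section \ref{necks}). The second is a foliation of the core of the handle by exact symplectic leaves, which thickens to a Liouville form as in \cite{Mit,Mas}. We obtain it from a foliation of higher dimension with concave ends (Section \ref{ends}). Donaldson hypersurfaces avoid these ends but have unwanted homology (Section \ref{hyp}). This homology lies in Milnor fibres contained in leaves, and we remove it by Dehn twists (Section \ref{surg}). Applications are given in Section \ref{app}.

\section{Preliminaries}

Manifolds are smooth and oriented, hyperplane fields are cooriented, and $I$ is a compact interval. A \emph{Liouville cobordism} from $Y$ to $Y'$ is a compact cobordism with a form $\la$ such that $d\la$ is symplectic, and the field $Z$ given by $\iota_Zd\la=\la$ enters along $Y$ (the concave end) and exits along $Y'$ (the convex end).

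The fibre of $SO(2n)/U(n)\to SO/U$ is $(2n-2)$-connected and has $\pi_{2n-1}=\Z$. Hence a stable complex structure on a connected $2n$-dimensional cobordism $T$, given by almost contact structures on the ends, comes from an almost complex structure off one point. The obstruction at that point is
$$o(T)=\tfrac{(-1)^n}2\,(e-c_n)\in\Z,$$
where $e$ and $c_n$ are the relative Euler and Chern numbers. Connected sum with the stably framed $S^n\x S^n$ raises it by one. We write $\overline T$ for the stably complex cobordism $T$ turned upside down.

We use the following results, in dimensions $2n\ge6$ and $2n-1$.

\begin{theorem}\label{known}
{\rm(a)} \cite{E,CE} An almost complex cobordism built on a contact manifold from handles of index at most $n$ is homotopic, relative to that manifold, to a Weinstein cobordism. For indices less than $n$ this holds also when $n=2$.

{\rm(b)} \cite{BEM} An almost contact structure which is contact near a closed set $A$ is homotopic relative to $A$ to a contact structure. If the complement of $A$ is connected and an overtwisted disc in it is also kept fixed, then the spaces of contact and of almost contact structures are weakly equivalent.

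{\rm(c)} \cite{EM} A connected almost complex cobordism between non-empty contact manifolds, with one concave component overtwisted, is homotopic relative to the boundary to a Liouville cobordism.

{\rm(d)} \cite{CMP} Contact $(+1)$-surgery on a loose Legendrian sphere gives an overtwisted manifold.
\end{theorem}

Apply (d) in a Darboux ball of $(Y,\xi)$, to a loose sphere formally isotopic to the standard unknot. We get $\xi^*$ on $Y^*=Y\#(S^{n-1}\x S^n)$, overtwisted over the ball. The structure $\xi$ is recovered by a Weinstein handle $h_\Lambda$ along a Legendrian sphere $\Lambda\subset Y^*$. A trivial handle $h^{n-1}$ followed by $h_\Lambda$ is a product as an almost complex cobordism. By (a) and (b) it is a Weinstein concordance from $\xi\#\xi_{ot}$ to $\xi$, trivial outside the ball, where $\xi_{ot}$ is the homotopically standard overtwisted sphere (cf.\ \cite{CMP}).

Let $P$ be a Weinstein domain with skeleton $L$. Let $Q_P$ be the contact boundary of the completion of $(P\x D^2,\la_P+\frac12(p\,dq-q\,dp))$. It contains the double $DP=\{q=0\}$. The complement of $L\x S^1$ is contactomorphic to $(\p P\x\R^2,\alpha+p\,dq)$. The contact flow $(q,p)\mapsto(e^{-t}q,e^tp)$ pushes every compact set disjoint from $L\x\{p=0\}$ into any neighbourhood of $DP$.

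\begin{definition}
A neck in $(Y,\xi)$ is a contact embedding of a neighbourhood of $DP\subset Q_P$.
\end{definition}

Cut $Y$ along a neck and glue in the halves $\{\pm q\ge0\}$ of $Q_P$. The result $Y'$ contains two copies of $P$ as Liouville hypersurfaces. Attaching $P\x D^2$ along them gives a Weinstein cobordism $C_P$ from $Y'$ to $Y$. It has one handle for each handle of $P$, attached along the union of the two copies of its core \cite{Av}.

\begin{definition}
A Liouville foliation on a compact manifold is a foliation $\F=\ker\theta$ of codimension one with a leafwise form $\la$, such that $d\la$ is symplectic on leaves and the leafwise field $Z$ is transverse to the boundary. It is slow if the boundary is concave or empty and the flow of $Z$ satisfies $\phi_t^*\theta\le Ce^{ct}\theta$ for $t\ge0$, with some $c<1$.
\end{definition}

A \emph{block} is a subset $A\x I$ with leaves $A\x\{\vt\}$ and $\la=\la_A$, where $A$ is a Liouville domain. A \emph{product end} is a boundary collar $\Gamma\x I\x S^1$ with leaves $\Gamma\x I\x\{\vt\}$ and $\la=e^t\alpha$. A foliation is \emph{minimal} if all leaves are dense. Write $d\theta=\eta\wedge\theta$. Then $L_Z\theta=\eta(Z)\theta$, and on leaves of dimension $2m$
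\begin{equation}\label{conf}
(d\la-\eta\wedge\la)^m=(1-\eta(Z))\,d\la^m .
\end{equation}

\begin{lemma}\label{slow}
Consider a slow Liouville foliation.

{\rm(a)} One can choose $\theta$ with $\eta(Z)<1$. After shrinking the intervals, $\theta$ can be taken to be a constant multiple of $d\vt$ on the product ends and on a given block.

{\rm(b)} Let $U$ be a compact domain in a leaf without holonomy and let $\delta$ be small. Replace the foliated neighbourhood $U\x[-\delta,\delta]$ by any bundle over $[-\delta,\delta]$ with a fibrewise Liouville form, without change near the boundary. Then the result is slow.

{\rm(c)} Let a Liouville domain $A$ be exactly embedded in a leaf, with trivial holonomy. After adding a leafwise exact form to $\la$ the foliation is still slow, and a nearby copy of $A$ is a leaf of a block.
\end{lemma}

\begin{proof}
(a) For $\max(c,0)<c'<1$ and large $T$, the form $\theta'=\int_0^Te^{-c't}\phi_t^*\theta\,dt$ satisfies $L_Z\theta'\le c'\theta'$. So does $b\,d\vt$, where $b$ is a cutoff function, non-increasing along $Z$ and equal to a large constant on the block or end. Take a homogeneous regularized maximum of the two.

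(b) Take $\theta$ with $\eta(Z)\le c'$ and write $\theta=e^fd\vt$ near $U$, with $|f|\le b$. Choose $T$ with $2b/T<1-c'$. The set swept by $U$ in time $T$ also has a foliated product neighbourhood. So for small $\delta$, a trajectory which leaves the modified part and returns within time $T$ returns with the same $\vt$. Each maximal run of such visits multiplies $\theta$ by at most $e^{2b}$. Thus the growth rate is at most $c'+2b/T<1$.

(c) Moser's argument gives coordinates $A\x I$ in which $\la-\la_A$ is leafwise exact. Leaves without holonomy form a residual set \cite{EMT}. Cut off the primitive near one of them and use (b).
\end{proof}

\section{Main theorem}\label{mainsec}

\begin{theorem}\label{main}
Let $T$ be a compact connected almost complex cobordism of dimension $2n\ge6$ from a contact manifold $(Y,\xi)$, possibly empty, to a non-empty manifold. Then $T$ has a Liouville form $\la$ inducing $\xi$ on $Y$, such that $d\la$ is homotopic relative to $Y$ to the given structure.
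\end{theorem}

We derive it from two statements. The first is proved in Section \ref{necks}, the second in Sections \ref{ends}--\ref{surg}.

\begin{proposition}\label{neck}
Let $T$ be as above, obtained by attaching $K\x I$ along $\p K\x I\subset Y$, where $K^{2n-1}$ is a connected handlebody with handles of index at most $n-2$. Then $(Y,\xi)$ contains a neck with connected $P$ such that $T\cong\overline{C_P}$ relative to $Y$, as stably complex cobordisms.
\end{proposition}

\begin{theorem}\label{fol}
Let $P$ be a connected Weinstein domain of dimension $2m\ge4$. Let $\zeta$ be an almost contact structure on $Q_P$, equal to $TP$ on $P\x I\subset P\x S^1$ and stably homotopic, relative to $P\x I$, to the structure induced from $P\x D^2$. Then $\zeta$ is homotopic relative to $P\x I$ to a slow Liouville foliation in which $P\x I$ is a block.
\end{theorem}

Call a smooth cobordism \emph{good} if the conclusion of Theorem \ref{main} holds for every $\xi$ and every almost complex structure extending $\xi$. Compositions of good cobordisms are good, and so are handles of index at most $n$.

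\begin{lemma}\label{wall}
For every compact connected $K^{2n-1}$, attaching $K\x I$ along $\p K\x I$ gives a good cobordism. The boundary $\p K$ may be empty.
\end{lemma}

\begin{proof}
Attach first the handles of $(K,\p K)$ of index at most $n$, multiplied by $I$. So we may assume that $K$ is as in Proposition \ref{neck}, and $T=\overline{C_P}$. Thus $T$ is obtained by attaching $(Q_P\setminus P\x I)\x I$ along the neck. The almost complex structure of $T$ defines a structure $\zeta$ on $Q_P$. Stably $\zeta$ is the double of the structure of $P\x I$, so Theorem \ref{fol} applies with $m=n-1$.

Choose $\theta$ by Lemma \ref{slow}(a), and extend $\la$ to a form on $Q_P$ equal to $\la_P$ on the block. Put $\beta=\la+q\theta$ on $Q_P\x[-R,R]$. Then $d\beta^n=n\,dq\wedge\theta\wedge d\la^m>0$, and on a level set of $q$
$$\beta\wedge d\beta^m=\la\wedge d\la^m+q\,(1-\eta(Z))\,\theta\wedge d\la^m .$$
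Hence both ends are convex when $R$ is large.

Over a slightly enlarged block $\beta=\la_P+q\,d\vt$. Subtract $\frac12d(q\chi\kappa)$, where $\chi$ is a cutoff function equal to $1$ on $P$, and $\kappa(\vt)$ has compact support, equals $\vt$ near $0$ and satisfies $\kappa'\le1$. On the ends this is only the change of coordinate $\vt\mapsto\vt-\frac12\chi\kappa$, so they stay convex. On $P\x[-\eps,\eps]\x[-R,R]$ the form is now $\la_P+\frac12(p\,dq-q\,dp)$, with $p=-\vt$.

Remove this set. The new face is concave, and it is contactomorphic to a tubular neighbourhood of $DP$ disjoint from $L\x\{p=0\}$. So it embeds in the neck. Glue it to a piece of the symplectization of $Y$ and round the corners.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $T$ is the trace of one handle of index $k\le2n-1$. If $k=2n-1$, apply Lemma \ref{wall} to a disc. Let $k\le2n-2$.

We need a manifold $\Delta$ such that $\Delta\x I\cong D^{2n-1}$ and $\p\Delta\x I$ is a Liouville domain. For $n\ge4$ take $\Delta=D^{2n-2}$. Lemma \ref{wall} in dimension $2n-2$ gives a form on $S^{2n-3}\x I$ in the homotopy class induced from $\C^{n-1}$. For $n=3$ take a Mazur manifold bounded by the Brieskorn sphere $\Sigma(2,5,7)$ \cite{AK}. This sphere is a quotient of $\widetilde{SL}_2(\R)$ by a lattice \cite{Mil}, so its product with $I$ is a Liouville domain \cite{McD,Mit}.

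Put $K_0=\Delta\x S^1$. A collar of $\p K_0$ multiplied by $I$ is the Liouville domain
$$B=(\p\Delta\x I)\x(S^1\x I).$$
Up to homotopy there is one almost complex structure on $K_0\x I\cong S^1\x D^{2n-1}$, and it restricts to that of $B$. For $n\ge4$ this is our choice. For $n=3$ it holds because $H^2(B)=0$ and $SO(6)/U(3)=\C P^3$.

Let $K_1=D^k\x S^{2n-k-1}$ be the boundary of a tube around the core of the handle, and let $K=K_1\#K_0$ be the interior connected sum. Attach $K\x I$ to $Y\x I$ along $\p K_1\x I$ only, and call the result $T'$. Write $K_i^\circ$ for $K_i$ minus a disc. Attaching $K_1^\circ\x I$ is the same as attaching the handle. Next, $K_0^\circ\x I$ is $S^1\x D^{2n-1}$ minus a neighbourhood of a proper arc, which is unknotted by general position. Hence $T'\cong T\natural(S^1\x D^{2n-1})$, and $T$ is obtained from $T'$ by a $2$-handle.

Restrict the almost complex structure of $T$ to $T'$. On $K_0^\circ\x I$ it extends over the missing disc, since it does so on $K_1\x I$. So on $B$ it is homotopic to the Liouville structure. Finally, $T'$ is obtained from $(Y\x I)\sqcup B$ by attaching a copy of $K\x I$ along the whole of $\p K\x I$. Lemma \ref{wall} completes the proof.
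\end{proof}

\section{Necks}\label{necks}

\begin{lemma}\label{bridge}
Let a neck $DP$, with $P$ connected and subcritical, cut a contact manifold $O^{2n-1}$ into two sides $O_\pm$, with $(O_\pm,DP)$ $(n-2)$-connected. Then every Legendrian sphere $\Lambda\subset O$ is Legendrian isotopic to one such that $\Lambda_\pm=\Lambda\cap O_\pm$ are hemispheres and $\Lambda=\Lambda'\x\{p=0\}$ near $DP$, where $\Lambda'\subset\p P$ is a Legendrian sphere.
\end{lemma}

\begin{proof}
The neck contains $\mathcal R=\p P\x\R\x[-1,1]$, with coordinates $(x,p,q)$ and form $\alpha+p\,dq$. A generic $\Lambda$ is transverse to $DP$ and misses the two skeleta in it. A family $\phi_q$ of contactomorphisms of $\p P$ lifts to the contactomorphism
\begin{equation}\label{lift}
(x,p,q)\mapsto\big(\phi_q(x),\,e^{g}(p-H),\,q\big).
\end{equation}
Here $\phi_q^*\alpha=e^g\alpha$. The function $H(x,q)$ can be prescribed for $|q|\le\frac12$, and $\phi_q$ can be taken to be the identity near $q=\pm1$.

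Let $c\subset\Lambda_-$ be the core of a handle of index at most $n-2$ attached to $\Lambda_+$. We show that this handle can be moved to the positive side.

By the connectivity assumption, $c$ is smoothly isotopic in $O_-$, relative to $\p c$, into $\mathcal R\cap\{q>-\frac12\}$. As $c$ is subcritical isotropic, Gromov's $h$-principle \cite[Ch.~7]{CE} achieves this by a contact isotopy supported in the interior of $O_-$. Generically the map $(x,q)$ on $\Lambda\cap\mathcal R$ is an embedding off finitely many points, and $c$ avoids them. Using (\ref{lift}) we arrange that $p|_\Lambda$ vanishes on $c$, with non-zero differential. Then $x$ is a Legendrian immersion of the hypersurface $\Pi=\Lambda\cap\{p=0\}$ near $c$. By general position we may assume that it embeds $c$, and that $x(c)\x\{0\}\x[-1,1]$ meets $\Lambda$ only in $c$.

Choose $\chi(x)\ge0$, supported near $x(c)$, so that in $\Pi$ the set $\{q+\chi\ge0\}$ is $\{q\ge0\}$ with a handle along $c$. Choose a compactly supported odd function $b(v)$ such that $b'(0)=1$, $b'$ decreases in $|v|$ while it is positive, and $b'$ is very small afterwards. Consider the contact Hamiltonian $\eps\chi(x)b(p/\eps)$, cut off near $q=\pm1$. In the coordinates $(x,v=p/\eps,q)$, its time one map converges smoothly to $q\mapsto q+\chi(x)b'(v)$ as $\eps\to0$. So the new $\Lambda_+$ is the old one with the handle in $\Pi$ attached, thickened in the direction of $v$.

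The roles of the two sides can be exchanged. Move handles of index $0$ and $1$ to make $\Lambda_-$ non-empty and connected. The complement of a small disc in $\Lambda_-$ is then built on $\Lambda_+$ from handles of index at most $n-2$. Move all of them. Finally use (\ref{lift}) to make $p$ vanish on $\Lambda$ near $q=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neck}]
We have $K=P_0\x I$, where $P_0$ has handles of index at most $n-2$. Form $Y^*$ and $\Lambda$ in a Darboux ball inside a tubular neighbourhood of $\p K$. Let $O\subset Y^*$ be what becomes of this neighbourhood.

The cobordism $C=\overline T\cup h^{n-1}$ ends at $Y^*$. Smoothly it is obtained by attaching $P_1\x D^2$ along two copies of $P_1=P_0\natural(S^{n-2}\x D^n)$. The hypersurface $DP_1$ lies in $O$, and each of its sides in $O$ is obtained from it by one handle of index $n-1$.

Choose on $C$ an almost complex structure in the given stable class which extends $\xi^*$. On $P_1\x D^2$ it is homotopic to the product structure for a subcritical Weinstein form on $P_1$. So $DP_1$ is a neck for an almost contact structure homotopic to $\xi^*$, relative to the complement of $O$ and to an overtwisted disc. By Theorem \ref{known}(b), after an isotopy supported in $O$ it is a neck for $\xi^*$, and $C\cong C_{P_1}$.

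Apply Lemma \ref{bridge} to $\Lambda$. In the concave end of $C_{P_1}$, the discs $\Lambda_\pm$ extend the two copies of $P_1$ to copies of $P=P_1\cup_{\Lambda'}h^{n-1}$. Therefore
$$C_P=C_{P_1}\cup h_\Lambda\cong\overline T\cup h^{n-1}\cup h_\Lambda\cong\overline T,$$
and the convex end of $C_P$ is $(Y,\xi)$.
\end{proof}

\section{Liouville foliations with concave ends}\label{ends}

\begin{theorem}[\cite{Me,BM}]\label{bm}
Let $Y^{2\ell+1}$, $\ell\ge3$, be compact and connected, with boundary $(\Gamma_-\sqcup\Gamma_+)\x S^1$ and $\Gamma_\pm\ne\emptyset$. Let $Y$ have an almost contact structure which near $\p Y$ is $S^1$-invariant and tangent to the fibres of the projection to $S^1$. Then $Y$ has a minimal Liouville foliation, given near $\p Y$ by this projection, concave over $\Gamma_-$ and convex over $\Gamma_+$. The loops of contact structures on $\Gamma_\pm$ are formally homotopic to the given constant loops. Moreover, $\phi_t^*\theta\le C\theta$ for $t\ge0$, wherever the flow is defined.
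\end{theorem}

The foliation comes from the relative form of Meigniez's theorem \cite[Theorem A$'$]{Me}. The Haefliger structure extends from $\p Y$ because $B\Gamma_1^+$ is simply connected. The form comes from \cite[Theorem B]{BM}, with zero Lee form.

The last assertion is not in the statement of that theorem, and we read it off from its construction. There $Z$ is a pseudo-gradient of a leafwise Morse function outside closed tubes around the critical circles, which are transversals. Flattening this function along the leaves of the tubes gives $g$ with $Zg\ge0$, strictly off the tubes. Choose $\theta$ closed near the tubes. Then $L_Z(e^{-ag}\theta)\le0$ for large $a$, which is the assertion.

\begin{lemma}\label{prod}
In Theorem \ref{bm}, after removing tubes around finitely many closed transversals, all ends can be made product ends. The new ends are concave. The contact structures on $\Gamma_\pm$ can be prescribed in their formal classes.
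\end{lemma}

\begin{proof}
For each end we need a Liouville foliation fibred over $S^1$ which joins two formally homotopic loops $\xi^-_\vt$, $\xi^+_\vt$, one of them constant. Apply a family of diffeomorphisms, starting from the constant loop, to make the homotopy constant on a Darboux ball. A Weinstein $1$-handle leads from $\xi^-_\vt\sqcup\xi_{ot}$ to $\xi^-_\vt\#\xi_{ot}$. By Theorem \ref{known}(b) this loop is homotopic to $\xi^+_\vt\#\xi_{ot}$ through contact forms $\alpha_{t,\vt}$, and $e^{at}\alpha_{t,\vt}$ is Liouville for large $a$. Finish with the concordance from $\xi^+_\vt\#\xi_{ot}$ to $\xi^+_\vt$ supported in the ball.
\end{proof}

Next we get rid of the convex end. The construction imitates the Hirsch foliation \cite{Hi}.

\begin{proposition}\label{model}
For every connected Weinstein domain $A^{2\ell}$, $\ell\ge4$, there is a minimal slow Liouville foliation $X$ with product ends, containing a block $A\x I$, such that $(X,A)$ is $(\ell-1)$-connected.
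\end{proposition}

\begin{proof}
Remove from $S^1\x S^{2\ell}$ tubes around a generator $\gamma_-$ of $\pi_1$ and around a contractible loop $\gamma_+$. Theorem \ref{bm} and Lemma \ref{prod} give a Liouville foliation $Y$ with concave end $(S_-,\xi_-)\x\gamma_-$, convex end $(S_+,\xi_+)\x\gamma_+$, and some further concave ends. Here $S_\pm$ are spheres.

Theorem \ref{known}(c) gives two Liouville cobordisms. Each has an additional overtwisted concave sphere, which absorbs the obstruction $o$.
\begin{enumerate}
\item $C_0$ goes from the unit cotangent bundle $S^*T^\ell$ to $(S_-,\xi_-)$. It is $\overline{D^*T^\ell}$ minus two balls.
\item $C_1$ goes from $(S_+,\xi_+)$ to $S^*T^\ell$. It is obtained from $D^*T^\ell$ by framed surgeries making it $(\ell-1)$-connected and by removing two balls.
\end{enumerate}
Make the form on the end $S^*T^\ell$ of $C_0$ invariant under translations. Rescale $Y$ and then $C_1$, adding collars, so that the contact forms match along $S_-$ and along $S_+$.

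Let $\widetilde C_0$ be the cover of $C_0$ given by $\bigoplus k_i\Z\subset\pi_1T^\ell$, with large pairwise coprime $k_i$. Its deck group is cyclic of order $\nu=\prod k_i$. Identify the covering torus with $T^\ell$ by rescaling. The concave end becomes the original hypersurface in $T^*T^\ell$, stretched by $k_i$ in the $i$-th fibre direction. So it encloses the convex end of $C_1$, and we add the region between the two to $C_1$.

Take the mapping torus of a generator of the deck group. On $S^*T^\ell$ the generator is a translation, so this end is a product, and we glue it to $C_1\x S^1$. The result $\Sigma$ fibres over $S^1$ with $(\ell-1)$-connected fibre. The $\nu$ copies of $S_-$ form a single product end, whose circle covers the base $\nu$ times. The same is true for the overtwisted spheres of $\widetilde C_0$.

Glue $\Sigma$ to $Y$ along both $S_+\x S^1$ and $S_-\x S^1$. The resulting $X_1$ is minimal and has only concave product ends. A passage through $Y$ multiplies transverse lengths by at most a constant independent of $\nu$, and a passage through $\Sigma$ divides them by $\nu$. So $X_1$ is slow for large $\nu$. In $X_1$ the loop $\gamma_-$ is conjugate to $\gamma_+^\nu=1$. The theorems of van Kampen and Mayer--Vietoris give $\pi_1X_1=\Z$ and $H_i(X_1)=0$ for $2\le i<\ell$.

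By minimality there is a closed transversal $\gamma$ passing once through $\Sigma$. It generates $\pi_1X_1$. The zeros of $Z$ have codimension at least $\ell$, so we may assume $Z\ne0$ along $\gamma$. Add to $\la$ a leafwise exact form, supported in a circle of flow boxes of size $\eps$ around $\gamma$, to make it radial near $\gamma$. A passage through this tube multiplies $\theta$ by $e^{O(\eps)}$, while the return time is bounded below independently of $\eps$. So the foliation stays slow. Remove a smaller tube, which creates a concave product end.

Let $Y'$ be $\p A\x D^2$ minus a tube around a contractible loop. Apply Theorem \ref{bm} and Lemma \ref{prod} to $Y'$, with the almost contact structure of $\p(A\x D^2)$, and glue $A\x S^1$ to its concave end. After rescaling, join its convex end to the end around $\gamma$ by $S^1$ times a three-holed sphere from Theorem \ref{known}(c). This is $X$. It is minimal, and it is slow because a trajectory crosses $Y'$ at most once. The loop $\gamma$ is now contractible, so $\pi_1X=\pi_1A$. The homology of $X_1$ then gives $H_i(X,A;\Z\pi_1A)=0$ for $i<\ell$.
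\end{proof}

\section{Donaldson hypersurfaces}\label{hyp}

On an exact almost K\"ahler manifold put $\nabla=d-ik\la$ on the trivial line bundle. A sequence of sections $s=s_k$ is \emph{approximately holomorphic} if $|\nabla^js|$ and $|\nabla^j\bar\p s|$ are $O(k^{j/2})$ for $j\le3$. It is \emph{transverse} along a complex distribution $\mathcal D$ if $\max(|s|,k^{-1/2}|\nabla_{\mathcal D}s|)$ has a positive lower bound independent of $k$.

We use Mohsen's version \cite{Mo} of Donaldson's theorem \cite{D}: \emph{an approximately holomorphic sequence has an arbitrarily small approximately holomorphic perturbation which is transverse along the complex tangencies of a given compact real hypersurface.} Fixed cutoff functions preserve approximate holomorphy, so this applies also to compact pieces of hypersurfaces.

Deform $P$ to a Stein domain with $\la=d^c\varphi$ \cite{CE}. We write $A_j$ for any domain $\{\varphi+|w|^2\le b\}\subset P\x\C^j$ with $b$ above the critical values of $\varphi$.

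\begin{proposition}\label{cut}
Let $X$ be a minimal slow Liouville foliation with product ends (possibly none) and leaves of dimension $2\ell\ge6$, containing a block $A_j\x I$, $j\ge1$. Then there is a complex function $s$ whose zero set $N$ is a closed submanifold transverse to the leaves, such that:
\begin{enumerate}
\item $N$ inherits a minimal slow Liouville foliation;
\item $(X,N)$ is $(\ell-1)$-connected;
\item a leaf of $N$ contains an exactly embedded $A_{j-1}$, isotopic in the leaf of $X$ to $\{w_j=0\}\subset A_j$.
\end{enumerate}
If $X$ is closed, $s$ can be any late term of an approximately holomorphic sequence transverse along $T\F$.
\end{proposition}

\begin{proof}
\emph{The complex structure.} Choose $\theta$ by Lemma \ref{slow}(a). At each point some $J$ on $T\F$ is compatible with $d\la$ and tamed by $d\la-\eta\wedge\la$. Indeed, if $\eta(Z)\ne0$, let $J$ preserve the symplectic plane dual to $\eta$ and $\la$. If $\eta(Z)=0$, choose $J$ with $|\eta||\la|<1$. Such $J$ form an open set of compatible structures, convex in a Cayley chart \cite[Appendix A]{MNW}. So there is a global choice. As $\eta=0$ on the ends and on the block, we can take $J$ cylindrical on the former and equal to the Stein structure on the latter.

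\emph{The section.} Write each end as $\Gamma\x[-1,1]\x S^1$. Choose on $\Gamma\x[-1,1]$ a sequence transverse along $\xi=\ker\alpha$ on $\{t=0\}$. Extend $\la$ to a form on $X$ and give $X\x(-\delta,\delta)$ the symplectic form $d(\la+u\theta)$. Extend $J$, so that $T\F$ is the field of complex tangencies of $X$. Multiply the chosen sections by $e^{-ku^2/2}$, cut them off and perturb again. We get an approximately holomorphic $s'$ which is transverse along $T\F$, and along $\xi$ on $\{t=0\}$.

On the ends, $\sigma=e^{-k(e^t-1)}$ is leafwise holomorphic. Cut it off in $\{t\ge\frac12\}$, where it is exponentially small, and put $s=s'+\sigma$. This section has no zeros near $\p X$, and $\bar\p s$ satisfies the same bounds as $\bar\p s'$.

It is also transverse along $T\F$. Note that $|\nabla\sigma|$ is comparable to $k|\sigma|$. Where $k^{1/2}|\sigma|$ is small, $\sigma$ is negligible. Where it is large, $\nabla\sigma$ dominates $\nabla s'$. In the remaining region $|t|=O(\log k/k)$, so $s'$ is transverse along $\xi$, while $\sigma=O(k^{-1/2})$ and $\nabla_\xi\sigma=0$.

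Hence the leaves of $N$ are nearly complex. Both $d\la$ and $d\la-\eta\wedge\la$ are positive symplectic forms on them, and $N$ is slow by (\ref{conf}).

\emph{Connectivity} (cf.\ \cite{D,MPP}). At a leafwise critical point of $\psi=\log|s|$ we have $|\p s|=|\bar\p s|=O(1)$. So $|s|$ is bounded below there, and $dd^c\psi=-k\,d\la+O(k^{1/2})$. Thus the leafwise Hessian has at least $\ell$ negative eigenvalues.

Take a disc of dimension less than $\ell$ with boundary in $N$. Let $c$ be the infimum of $\max\psi$ over its leafwise deformations, and suppose $c>-\infty$. Cover $\{\psi=c\}$ by finitely many foliation charts. In each of them, either $\psi$ is leafwise regular, or it is strictly concave in $\ell$ leafwise coordinates. A generic disc misses the maxima in these coordinates. Flow it down in each chart in turn. These flows never increase $\psi$, and they lower it by a definite amount at points which they move by a definite distance. Every point of the disc near the level $c$ is eventually so moved. This contradicts the choice of $c$.

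So the disc can be pushed into $N$ along the leaves. This gives (2). It also shows that each leaf of $X$ meets $N$ in a connected set, so $N$ is minimal.

\emph{The block.} Work in one leaf, with the metric multiplied by $k$. Let $u$ be the $L^2$-minimal solution of $\bar\p u=\bar\p s$ on $A_j$. Let $f$ be a smoothing of $-a\operatorname{dist}(x,\cdot)$, with $a$ small. As in \cite{BC}, $ue^f$ is minimal for the weight $e^{-f}$, so H\"ormander's estimate gives
$$\int|u|^2e^f\le C\int\big(|\bar\p s|^2+a^2|u|^2\big)e^f .$$
Hence $u=O(k^{-1/2})$ in $C^1$ away from $\p A_j$. Subtracting a cutoff of $u$, we deform $s$ through transverse sections to $s_1$, which is holomorphic on a slightly smaller $A_j$.

Consider $s_1+\tau w_je^{-k(\varphi+|w|^2-b')}$ for $|\tau|<2$, with $b'$ slightly below $b$. The new term is exponentially small near $\p A_j$, and we cut it off there. The singular points of these hypersurfaces form an analytic set, proper over the $\tau$-disc and missing $\tau=0$. So singular values of $\tau$ are discrete, and we can join $0$ to a point near $1$ avoiding them. At the end of this path the zero set is exponentially close to $\{w_j=0\}$ on a smaller domain. We have a compactly supported family of symplectic hypersurfaces of the leaf, and Moser's argument gives (3).
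\end{proof}

Let $\dim P=2m$. Apply Proposition \ref{model} to $A_3$, and then apply Proposition \ref{cut} and Lemma \ref{slow}(c) three times. Call the last two hypersurfaces $N$ and $Q$:
$$P\x I\subset Q^{2m+1}\subset N^{2m+3}\subset X .$$
A rescaled copy of the original $P$ embeds exactly in $A_0$, so we may assume that $P\x I$ is a block. The manifolds $Q$ and $N$ are closed. The pair $(X,P)$ is $(m+2)$-connected, the pair $(N,Q)$ is $m$-connected, and $\pi_iP\cong\pi_iN$ for $i\le m$.

Let $B(y,R)$ denote a ball in a leaf of $N$, for the metric multiplied by the last $k$. A \emph{box} is a symplectic copy $V\subset Q\cap B(y,R)$ of a large compact part of $\{h=0\}\subset\C^{m+1}$, isotopic to it through symplectic hypersurfaces in a Darboux chart. Here $h$ is a generic polynomial with leading form a multiple of $\sum z_i^d$, and $d\ge d_0$ for a fixed large $d_0$. So $V$ is a Milnor fibre. It is $(m-1)$-connected, and $H_m(V)$ has a basis of Lagrangian vanishing spheres, which we call \emph{basic}.

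The stable framing inherited from the ball defines a quadratic refinement $\q$ of the intersection form, with values in $\Z$ for $m$ even and in $\Z/2$ for $m$ odd. On basic spheres it has a common value $\epsilon=\pm1$. The lattice contains a hyperbolic plane, so it is generated by classes with $\q=0$. We use the theorem of Ebeling and Janssen \cite{Eb,J}: \emph{the classes $x$ with $\q(x)=\epsilon$ and $x\cdot H_m(V)=\Z$ form a single orbit of the group generated by the Dehn twists in the basic spheres.} These classes are the \emph{vanishing cycles} of $V$.

\begin{proposition}\label{box}
For every $R$ there is $R'$ such that, for all large $k$ and all $y\in N$, some box $V$ satisfies $Q\cap B(y,R)\subset V\subset B(y,R')$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $y_k$ with $k\to\infty$ and $R'\to\infty$. In rescaled Darboux charts, a subsequence of the sections converges to $fe^{-|z|^2/4}$, with $f$ entire. The limit is transverse on $\C^{m+1}$.

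Choose a polynomial $h$ as above which is close to $f$ on $B_{R+2}$. Choose $\rho>R+2$ so that $\{h=0\}\cap B_\rho$ is the full Milnor fibre and contains the basic spheres. Let $f_1$ be a Taylor polynomial of $f$, very close to $f$ on $B_{\rho+2}$, and put $g=h-f_1$. Then $g$ is small on $B_{R+2}$, and $f+g$ is very close to $h$ on $B_{\rho+2}$.

Since $ge^{-|z|^2/4}$ decays, the sections given by $f+\tau g$, $|\tau|<2$, are transverse off a compact set. As before, singular values of $\tau$ are discrete. Choose a path avoiding them from $0$ to a point very near $1$. Add $\tau ge^{-|z|^2/4}$, cut off at a large fixed radius, to $s_k$. For large $k$ the zero sets stay smooth and symplectic along the path, and the last one contains a copy of $\{h=0\}\cap B_\rho$. Moser's isotopy carries this copy back to $Q$. The isotopy has bounded support and is small on $B_{R+1}$, a contradiction.
\end{proof}

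Put $G=\pi_1P$.

\begin{corollary}\label{gen}
For some $R$ independent of $k$, classes in these boxes generate $H_m(Q,P;\Z G)$.
\end{corollary}

\begin{proof}
The pair $(B(y,R'),V)$ is $m$-connected. A thin enough neighbourhood of $B(y,R-1)$ in $N$ can be pushed into $B(y,R)$, preserving $Q$. Subdivide a relative $(m+1)$-cycle of $(N,Q)$ finely, and push its $m$-skeleton into $Q$ one dimension at a time. At each stage the radius grows from $R$ to about $R'$, so only $m+2$ radii occur. In the end every simplex lies in some $(B(y,R'),V)$. It remains to note that $H_{m+1}(N,Q;\Z G)\to H_m(Q,P;\Z G)$ is onto.
\end{proof}

We fix three sizes, and then a large $k$. Every ball of radius $R_0$ contains a box, which we call \emph{tiny}. A \emph{small} box at $y$ contains $Q\cap B(y,R_0+2)$ and lies in $B(y,R_1)$. We choose $R_1$ so that small boxes suffice in Corollary \ref{gen}. A \emph{large} box at $y$ contains $Q\cap B(y,R_1+2R_0+2)$.

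\section{Surgery on Lagrangian spheres}\label{surg}

In this section we prove Theorem \ref{fol}. Cut $Q$ along a leaf near a Lagrangian sphere $S$, reglue by the Dehn twist $\tau_S^{\pm1}$, and interpolate between the two primitives. We get a Liouville foliation on the manifold obtained by attaching a positive or a negative Lefschetz handle along $S$ (cf.\ \cite{MT}). A positive handle is almost complex. A negative one is a positive one turned upside down, so it has $o=1$.

\medskip\noindent{\bf A null-bordism.}
The preimage of a generic ray under $s$ is a hypersurface of $N$ bounded by $Q$. Its inclusion in $X$ is a normal map with respect to $T\F$. By interior surgery we get an $(m+1)$-connected normal map $\rho:E\to X$ with $\p E=Q$.

The pairs $(E,P\x I)$ and $(E,Q\setminus P\x I)$ are $m$-connected. By handle trading, after connected sums with $S^{m+1}\x S^{m+1}$ the manifold $E$ is $P\x D^2$ with $r$ handles of index $m+1$. They give a basis $b_1,\dots,b_r$ of
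$$\K(E)=\pi_{m+2}(\rho)\cong H_{m+1}(E,P;\Z G).$$
This module carries Wall's forms $\langle\,,\rangle$ and $\mu$ \cite[\S5]{W}. A value of $\mu$ is \emph{constant} if it is a multiple of $1\in G$.

\begin{proposition}\label{link}
For any choice of $r$ signs there are Lefschetz handles $h_1,\dots,h_r$ with these signs over which the normal map extends, complex linearly, with the following property. There are classes $z_i\in\K(E\cup h_i)$, passing once over $h_i$, such that
\begin{equation}\label{lag}
\langle z_i,b_j\rangle=\delta_{ij},\qquad\langle z_i,z_j\rangle=0\quad(i\ne j),\qquad\mu(z_i)=0 .
\end{equation}
The handles are attached, away from $P$, in an arbitrarily thin neighbourhood of a compact part of a leaf without holonomy.
\end{proposition}

\begin{proof}
Let $\LL$ be a leaf of $N$ without holonomy which does not contain $P$. It is dense. So it contains infinitely many parallel copies of every box, and also a copy of $A_1$. In particular $\pi_1\LL\to G$ is onto.

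A basic sphere bounds a Lagrangian thimble in the Darboux chart, so the normal map extends over its handle, with image in the ball. Given finitely many boxes in $\LL$, let $E^*$ be $E$ with positive handles on all their basic spheres, attached at distinct nearby heights. Choose for each handle a class in $\K(E^*)$ passing once over it and over no other new handle, with parallel choices for parallel copies. By linearity, each class $x$ of a box gives $[x]\in\K(E^*)$. These handles serve only for the computation.

\emph{Step 1: the homology classes.} We look for $y_i\in\K(E)$ and
$$v_i=u_i+\textstyle\sum_jg_{ij}x_{ij},\qquad g_{ij}\in G,$$
such that $y_i+[v_i]$ satisfy (\ref{lag}), except that $\mu$ is only required to be constant. Here $u_i$ is a vanishing cycle of a large box, and $u_i\cdot f_i=1$ for a class $f_i$ with $\q(f_i)=0$ in a tiny box at its centre. The $x_{ij}$ are classes with $\q=0$ in small boxes. Every term has its own box, and these boxes lie in pairwise disjoint balls of $\LL$.

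Choose the $u_i$ first. The cocores of the handles of $E$ are dual to the $b_j$. Corollary \ref{gen} and the exact sequence
$$H_{m+1}(E,P)\to H_{m+1}(E,Q)\to H_m(Q,P)$$
give $y_i$ and $v_i$ satisfying the first equation. We pass to parallel copies to make the balls disjoint.

Take a hyperbolic pair $e,f$ in a small box. Take four parallel copies of it in $\LL$, at heights $t_1<t_2<t_3<t_4$, in a thin chart disjoint from everything used so far. Put $a=e_3-e_1$ and $a'=f_4-f_2$. These cycles bound the cylinders $e\x[t_1,t_3]$ and $f\x[t_2,t_4]$. Hence $\langle[a],[a']\rangle=\pm1$, both classes are orthogonal to all previous ones, and their values of $\mu$ are constant. Add $\pm ga$ to $v_i$ and $a'$ to $v_j$. If $i\ne j$, this changes the corresponding product by $\pm g$. If $i=j$, it changes $\mu$ by $\pm g$ and a constant. Finitely many such moves complete the step.

\emph{Step 2: the spheres.} Join the large box of $u_i$ to the box of $x_{ij}$ by a path in $\LL$ representing $g_{ij}$. Let it start at distance $R_0+R_1+1$ from the centre of the large box and never come closer. Place small boxes along it at unit steps. They are disjoint from $f_i$, and consecutive boxes, including the large one, share a tiny box.

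Let $U$ be a neighbourhood of all basic spheres of the small and large boxes, put in general position. It is a plumbing. Collapsing each box to a point maps $U$ to the graph with one edge for each intersecting pair of boxes. Let $\Phi$ be the fundamental group of the relevant component of this graph. It is free, and $\pi_1U\to G$ factors through it. The paths lift $v_i$ to $H_m(U;\Z\Phi)$.

Let $\V\subset H_m(U;\Z\Phi)$ consist of the classes of Lagrangian spheres obtained from basic spheres by twists in basic spheres. It contains the vanishing cycles of every box. It is invariant under $\tau_w(z)=z\pm(z\cdot w)w$ for $w\in\V$. We claim that $v_i\in\V$. Put $f=f_i$ and
$$\V_0=\{w\in\V:\ w\cdot f=0,\ w+f\in\V\}.$$
This set is invariant under the twists which fix $f$. By the theorem of Ebeling and Janssen, it contains the vanishing cycles of the first shared tiny box, regarded as classes of the large box. Consecutive boxes have vanishing cycles $w,w'$ with $w\cdot w'=1$, coming from the shared tiny box, and then $\tau_w\tau_{w'}w=\pm w'$. By induction, $\V_0$ contains all vanishing cycles of the small boxes along the lifted paths.

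If $w\in\V_0$, $z\cdot f=1$ and $z\cdot w\in\Z$, then
$$\tau_w^{-1}\tau_{w+f}(z)\in z\pm w+\Z f .$$
Vanishing cycles generate the homology of each box. So starting from $u_i$ we reach $v_i+cf\in\V$ for some $c\in\Z$. Twists preserve $\q$, hence $\q(u_i+cf)=\epsilon$, and $u_i+cf$ is a vanishing cycle of the large box. Twists in that box take it to $u_i$ and fix the other terms. This proves the claim.

Let $S_i\subset U$ be a sphere in the class $v_i$. Attach $h_i$ along $S_i$, at distinct heights above the handles of $E^*$. The Lefschetz fibration with fibre $U$ and the basic spheres as vanishing spheres is homotopy equivalent to a graph. Extend $\rho$ over $h_i$ through it. The bundle map extends over a Lefschetz handle of either sign exactly when the Maslov class of the sphere in $\pi_m$ of the unitary group vanishes. This is so for basic spheres. If it is so for $S$ and $S'$, then it is so for $\tau_{S'}^{\pm1}S$, which bounds a thimble in the Lefschetz fibration given by $S$ and $S'$.

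\emph{Step 3: the forms.} Consider the Lefschetz fibration with fibre $U$ and all the handles. The core of $h_i$ minus the combination $v_i$ of basic cores is a spherical class $m_i$ in it. Put $z_i=y_i+[v_i]+m_i$, which lies in $\K(E\cup h_i)$.

The class $m_i$ is orthogonal to $\K(E)$. Its products with $m_j$ and $[v_j]$ are computed from intersection numbers of vanishing spheres in the fibre. The boxes occurring in $v_1,\dots,v_r$ are disjoint. So these products vanish for $i\ne j$, and for $i=j$ they are integers, already in $\Z\Phi$. As $\Phi$ has no element of order two, $\mu(m_i)$ is constant. Thus (\ref{lag}) holds, except that $\mu(z_i)$ may be a non-zero constant.

\emph{Step 4: the constants.} Let $m$ be odd. Then $\mu(z_i)$ is determined by $\langle z_i,z_i\rangle$. Restrict $y_i+[v_i]$ to a class in $H_{m+1}(E,U;\Z G)$ and intersect it with its translate to a slightly higher leaf. The result differs from $\langle z_i,z_i\rangle$ by a number depending only on the sign of $h_i$. Adding $\pm a+a'$ to $v_i$ changes it by $\pm2$, since $e\cdot e=f\cdot f=0$. So we can choose $v_i$ in Step 1 to get $\mu(z_i)=0$.

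Let $m$ be even. Then the constant lies in $\Z/2$. Take a Lagrangian sphere $S$ representing a vanishing cycle of the large box with $S\cdot u_i=1$. Attach two identical positive handles along $S$, just above $h_i$, and slide $h_i$ past them. Its attaching sphere becomes $\tau_S^{\pm2}S_i$, and $z_i$ changes by the matching sphere of the two handles. This sphere is orthogonal to all our classes. Mapping both handles to one Lefschetz critical point immerses its neighbourhood in $\C^{m+1}$, compatibly with the framing, and the image of the sphere is the Whitney sphere. So it has $\mu=1$. Hence the slide changes $\mu(z_i)$ by one and no other value in (\ref{lag}). Now discard the two auxiliary handles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fol}]
Let $E'=E\cup h_1\cup\dots\cup h_r$. By Lemma \ref{slow}(b), the Liouville foliation on $\p E'$ is slow. After shrinking $I$ it contains the block $P\x I$.

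By (\ref{lag}), the $z_i$ are represented by disjoint framed embedded spheres, and $b_i,z_i$ form a preferred basis of $\K(E')$. Surgery on these spheres gives $E''$ with the same boundary, such that $P\to E''$ is a simple homotopy equivalence \cite[\S5]{W}. The complement of the block in $\p E''$ has fundamental group $G$. Since $\dim E''\ge6$, the $s$-cobordism theorem gives $E''\cong P\x D^2$ relative to $P\x I$. So $\p E'\cong Q_P$. The stable complex structure of the foliation extends over $E''$, which retracts to the block. Hence it is the standard one.

Within this stable class the almost contact structure is determined by $o(E'')$. If $r_-$ of the handles are negative, then
$$o(E'')=o(E)+r_--r,\qquad0\le r_-\le r .$$
Adding $j$ copies of $S^{m+1}\x S^{m+1}$ to $E$ raises $o(E)$ by $j$ and $r$ by $2j$. So every integer occurs as $o(E'')$, in particular the one given by $\zeta$.
\end{proof}

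This completes the proof of Theorem \ref{main}.

\section{Some applications}\label{app}

\begin{corollary}
For $n\ge3$ the following manifolds are Liouville domains:
\begin{enumerate}
\item $M\x[0,1]$, for every closed almost contact $M^{2n-1}$;
\item every closed connected stably complex $2n$-manifold with any positive number of open balls removed.
\end{enumerate}
Moreover, any finitely many closed almost contact $(2n-1)$-manifolds together bound a connected Liouville domain, with contact structures in the given homotopy classes.
\end{corollary}

\begin{proof}
The manifolds in (1) and (2) are almost complex. For the last assertion, take a connected stably complex null-bordism, which exists since $\Omega^U_{2n-1}=0$. Make $o$ vanish by connected sums with $S^n\x S^n$ or $S^{n-1}\x S^{n+1}$.
\end{proof}

In particular, in dimensions at least five, all closed products and bundles considered in \cite{HW} carry Liouville fillable, hence tight, contact structures. For Weinstein fillings there are topological obstructions \cite{BCS}. Earlier it was shown in \cite{ACS} that every closed oriented manifold of odd dimension is dominated by a Liouville fillable one.

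\begin{corollary}
Let a connected hypersurface $N$ cut a closed manifold $M^{2n}$, $n\ge3$, into two parts $W_\pm$. Then $N$ is the fold locus of a strong symplectic fold of convex type, positive on $W_+$, if and only if $M$ has a stable complex structure with $c_n[M]=\chi(W_+)-\chi(W_-)$.
\end{corollary}

\begin{proof}
By the formula for $o$, the condition says that $W_+$ and $\overline{W_-}$ have almost complex structures inducing the same almost contact structure on $N$. So it is necessary. If it holds, Theorem \ref{main} makes both parts Liouville domains, with formally homotopic contact structures $\xi_\pm$ on $N$.

We now follow Lazarev \cite{L}. Both $\xi_\pm$ are obtained from one overtwisted structure by Weinstein concordances. Their attaching sets are isotropic, hence generically disjoint. Attaching both sets of handles gives a contact structure which is reached by a concordance from $\xi_+$ as well as from $\xi_-$. Add these concordances to $W_\pm$.
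\end{proof}

For example, let $H$ be the hyperplane bundle. The stable structure $H^{\oplus n}\oplus\overline H$ on $\overline{\C P^n}$ has $c_n=n-1$. So for $n\ge3$ complex projective space has a strong symplectic fold whose locus is the boundary of a ball. As remarked in \cite{HW}, this is impossible for $n=2$.

\section{Concluding remarks}

The hypotheses of Theorem \ref{main} are sharp. The upper end must be non-empty by Stokes' theorem. The theorem fails in dimension four, for instance for the punctured $\overline{\C P^2}$ (see \cite{HW}). The contact structure on the convex end cannot be prescribed, since every Liouville filling of the standard sphere is a ball \cite{McD}.

For the last reason the method does not produce closed symplectic manifolds of given topology. For that one would have to match the convex end with the boundary of a neighbourhood of a symplectic divisor, and we do not know how to do this.

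\end{document}
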